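# Gaussian fluctuations and the mesoscopic transition for Riesz gases in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study linear statistics of $N$ particles in $\mathbb R^d$ with interaction $|x|^{-s}$, $0<s<d$, in a general confining potential. For every $d$ and every $s\ge d-2$, we establish the mesoscopic phase diagram at all intermediate temperatures and at fixed high temperature. The fluctuations are white noise below the Debye length, a fractional Gaussian field above it, and an explicit interpolation at that length.

We also prove central limit theorems at *every* fixed temperature, with no hypothesis on phase transitions, once the potential is perturbed at random by an arbitrarily small amount. They cover the three-dimensional Coulomb gas and, at the global scale, all exponents $0<s<d$. The proofs rest on a sharp lower bound for variances and, at high temperature, on a spectral gap which is uniform in $N$.

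## 1 Introduction

### 1.1 Setting of the problem

Fix $d\ge1$ and $0<s<d$, and let $g(x)=|x|^{-s}$. The Riesz gas with potential $V$ and inverse temperature $\beta=\beta_N$ is the measure
$$d\mathbb P_N^V=Z_N^{-1}e^{-\beta H_N}dx_1\cdots dx_N,\qquad H_N=\sum_{i<j}g(x_i-x_j)+N\sum_iV(x_i).$$
It is the Coulomb gas when $s=d-2$. Its behaviour is governed by
$$\alpha=N\beta,\qquad \gamma=\beta N^{s/d}.$$
The second parameter compares the interaction of neighbouring particles with the temperature. *Fixed temperature* means that $\gamma$ is constant. *Intermediate temperature* means that $\alpha\to\infty$ and $\gamma\to0$.

When $\alpha\to\infty$, the empirical measure converges to the equilibrium measure $\mu_V$, the probability measure which minimizes
$$\mathcal E_V(\mu)=\tfrac12\mathcal I(\mu)+\int V\,d\mu,\qquad \mathcal I(\mu)=\iint g(x-y)\,d\mu(x)\,d\mu(y).$$
We study the fluctuations of $X_f=\sum_if(x_i)$, both for a fixed $f$ and for the mesoscopic functions $f_\eta=f((\cdot-E)/\eta)$.

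For the one-dimensional log-gas, Dworaczek Guera, Lambert and Peilen [DLP] found a transition from random matrix to Poisson fluctuations at $\eta\asymp1/\alpha$. They raise the problem of the corresponding diagram for general $s$ and $d$. Behind it lies an older problem: whether linear statistics are Gaussian at fixed temperature beyond a few low-dimensional cases. This paper addresses both.

### 1.2 Main results and assumptions

**Assumptions 1.1.** The potential is $C^2$, $V(x)/\log|x|\to\infty$ at infinity, and $\alpha\to\infty$. Except in Theorem 1.2(ii), $s\ge d-2$ and $\gamma$ is bounded.

We call $E$ a *bulk point* if $\mu_V$ has a continuous positive density near $E$. The effective potential is $V_{\rm eff}=g*\mu_V+V-c_V$, normalized to vanish $\mu_V$-almost everywhere. Let $\mathsf H$ be the completion of $C_c^\infty(\mathbb R^d)$ for the norm
$$\|f\|_{\mathsf H}^2=\frac1{(2\pi)^d}\int\frac{|\hat f(\xi)|^2}{\hat g(\xi)}\,d\xi,\qquad \hat g(\xi)=c_{d,s}|\xi|^{s-d}.$$
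Let $\mathsf H_V\subset\mathsf H$ consist of the functions which are constant $\mu_V$-almost everywhere, and set
$$\sigma_V^2(f)=\inf_{v\in\mathsf H_V}\|f-v\|_{\mathsf H}^2 .$$
We call $V$ *off-critical* if the $C_c^\infty$ functions which are constant on a neighbourhood of $\{V_{\rm eff}=0\}$ are dense in $\mathsf H_V$. This holds when that set is the closure of a Lipschitz open set, connected or not, on which $\mu_V>0$.

We measure the distance to a Gaussian law by
$$\mathbf d^V(X,\sigma^2)=\sup_{|z|\le1}\Big|\log\mathbb E_N^V e^{z(X-\mathbb E_N^VX)}-\tfrac12z^2\sigma^2\Big|.$$
If it tends to $0$, then $X-\mathbb EX\to\mathcal N(0,\sigma^2)$ in law and in every Wasserstein distance.

**Theorem 1.2 (Global CLT).**

(i) *Let $f\in C_c^2(\mathbb R^d)$. For every compact interval $J$,*
$$\int_J\mathbf d^{V+tf}\big(\sqrt\beta X_f,\ \sigma^2_{V+tf}(f)\big)\,dt\longrightarrow0 .$$

(ii) *Let $0<s<d$ and $\beta\gg1/N$ be arbitrary. Suppose that $\mu_V$ has a smooth positive density on a connected open set $\Omega$. Let $f=g*\phi$ with $\phi\in C_c^\infty(\Omega)$ and $\int\phi=0$. If $J$ is a compact interval and $\mu_V-t\phi>0$ on $\Omega$ for $t\in J$, then*
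$$\int_J\mathbf d^{V+tf}\big(\sqrt\beta X_f,\ \|f\|_{\mathsf H}^2\big)\,dt\longrightarrow0 .$$

(iii) *There is $\gamma_0>0$, depending only on $d$, $s$ and $\|\mu_V\|_\infty$, such that if $\gamma\le\gamma_0$ and $V$ is off-critical, then $\mathbf d^V(\sqrt\beta X_f,\sigma_V^2(f))\to0$ for all $f\in C_c^2(\mathbb R^d)$.*

Part (i) needs no regularity of the support of $\mu_V$. A single random perturbation serves for all test functions.

**Corollary 1.3.** *Let $W$ be the centred stationary Gaussian field with spectral density $(1+|\xi|^2)^{-d-3}$, and let $\varepsilon>0$. For every $f\in C_c^\infty(\mathbb R^d)$,*
$$\mathbf d^{V+\varepsilon W}\big(\sqrt\beta X_f,\ \sigma^2_{V+\varepsilon W}(f)\big)\longrightarrow0\quad\text{in probability with respect to }W.$$

For example, take $d=3$, $s=1$, any fixed $\gamma>0$, and $f$ supported in the bulk. Conditionally on $W$, the variable $N^{-1/6}(X_f-\mathbb EX_f)$ is then asymptotically normal with the free field variance $(4\pi\gamma)^{-1}\int|\nabla f|^2$.

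We turn to mesoscopic scales. For a bulk point $E$, set
$$n_\eta=N\mu_V(E)\eta^d,\qquad \lambda=\alpha\mu_V(E)\eta^{d-s}.$$
The transition takes place at $\lambda\asymp1$, that is, at the Debye length $\alpha^{-1/(d-s)}$.

**Theorem 1.4 (Mesoscopic CLT in the bulk).** *Let $\gamma\le\gamma_0$, let $E$ be a bulk point and let $N^{-1/d}\ll\eta\ll1$. Let $f$ be bounded and measurable with compact support.*

1. *(Rigid regime) If $\lambda\to\infty$ and $f\in\mathsf H$, then $\mathbf d^V\big(\sqrt{\beta\eta^{-s}}X_{f_\eta},\|f\|_{\mathsf H}^2\big)\to0$.*
2. *(Poisson regime) If $\lambda\to0$, then $\mathbf d^V\big(n_\eta^{-1/2}X_{f_\eta},\|f\|_{L^2}^2\big)\to0$.*
3. *(Critical regime) If $\lambda\to\lambda_*\in(0,\infty)$, then $\mathbf d^V\big(n_\eta^{-1/2}X_{f_\eta},\Sigma_{\lambda_*}^2(f)\big)\to0$, where*
$$\Sigma^2_{\lambda_*}(f)=\frac1{(2\pi)^d}\int\frac{|\hat f(\xi)|^2}{1+\lambda_*\hat g(\xi)}\,d\xi .$$

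No rate is imposed on $\alpha\to\infty$, and the only smoothness required of $f$ is that the limiting variance be finite. For $s>d-1$, all three regimes therefore include the number of particles in a ball.

Since $\lambda=\gamma\mu_V(E)(N^{1/d}\eta)^{d-s}$, the last two regimes force $\gamma\to0$. Only the rigid regime exists at lower temperatures, and there we have the following result.

**Theorem 1.5 (Rigid regime at every temperature).** *Let $E$ be a bulk point, $\eta\to0$ and $\lambda\to\infty$. Let $f=g*\phi$ with $\phi\in C_c^\infty(\mathbb R^d)$ and $\int\phi=0$, and set $V_{N,t}=V-tf_\eta/\alpha$. There is $C$ such that, for every $L>0$,*
$$\limsup_{N\to\infty}\int_{-L}^L\mathbf d^{V_{N,t}}\big(\sqrt{\beta\eta^{-s}}X_{f_\eta},\ \|f\|_{\mathsf H}^2\big)\,dt\le C .$$

Hence the CLT holds in probability when $t$ is uniform in $[-L_N,L_N]$ and $L_N\to\infty$ slowly. This perturbation changes the equilibrium density by $O(|t|/\lambda)=o(1)$. In the Coulomb case, every $f\in C_c^\infty$ has the required form.

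The results for $\gamma\le\gamma_0$ come from a functional inequality. Write $D_iF=F-\mathbb E[F\mid x_j,\ j\ne i]$.

**Theorem 1.6 (Spectral gap).** *If $\gamma\le\gamma_0$ and $\alpha\ge1$, then every symmetric $F\in L^2(\mathbb P_N^V)$ satisfies*
$$\operatorname{Var}F\le(1+C\gamma^{d/s})\sum_{i=1}^N\mathbb E(D_iF)^2 .$$

These results have the following limits. We centre by the exact mean and give no rates. For $\gamma>\gamma_0$, we do not prove the CLT for a prescribed potential. For $s<d-2$, we prove only Theorem 1.2(ii).

### 1.3 Connection with the literature

**Logarithmic gases.** The CLT at fixed temperature is due to Johansson [Jo] on the line, and to [LS, BBNY] in the plane. Intermediate temperatures are treated in [Se1] and [DLP]. See [BL] for the fluid phase of the planar gas.

**Riesz gases and higher dimensions.** For Coulomb gases with $d\ge3$, the CLT of [Se1] is conditional on the absence of phase transitions and on an improved rate in the free energy expansion. Boursier [Bo] treats the Riesz gas on the circle. Peilen and Serfaty [PS] prove local laws for $d-2<s<d$, and a CLT for small $s$ in dimensions one and two at small mesoscopic scales. For fixed $\alpha$ and $s<d/2$, a CLT is proved in [DGR]. Debye screening for weakly coupled grand canonical Coulomb systems was obtained by cluster expansions in [BF, Im].

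**Methods.** Bochner identities for continuum Glauber dynamics were developed in [KL, BCDP]. Kondratiev, Kuna and Ohlerich [KKO] observed that positive definiteness of $1-e^{-\phi}$, for a pair potential $\phi$, gives a spectral gap. Conditioning on all but two particles is the local-to-global method, see [Op]. Mean value inequalities and maximum principles for Coulomb correlation functions are due to Thoma [Th]. Our lower bounds are Cramér–Rao inequalities of the type used by Mermin [Me]. Averaging over a perturbation is familiar from disordered systems [AW, GG].

### 1.4 Strategy of the proof

Loop equations contain an error term whose available bounds exceed the fluctuations in high dimension. We avoid this term. The second derivative of the log-Laplace transform of $X_f$ is a variance under a tilted gas, so it suffices to find the asymptotics of variances.

**Every temperature.** A law of large numbers already gives a lower bound on the variance with the sharp constant. The integral of the variance over the tilt is a difference of two means, and it matches the integral of the lower bound. The lower bound is therefore attained for most tilts.

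**High temperature.** The kernel $1-e^{-\beta g}$ is positive definite up to a small short-range error. In the Bochner identity this error is multiplied by a conditional density, which is not bounded uniformly in $N$. Inequality (2.3) absorbs it into the second-order term of the identity. The positive part of the kernel then yields the matching upper bound.

### 1.5 Notations and conventions

We write $\hat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$ and $\mu(f)=\int f\,d\mu$, and we identify measures with their densities. We use four standard facts; see [Se2, GZ] for the first two.

**(F1)** The measure $\mu_V$ is compactly supported. It is characterized by $V_{\rm eff}\ge0$ quasi-everywhere and $V_{\rm eff}\le0$ on its support. For $s\ge d-2$ its density is bounded (Lemma A.2), so $V_{\rm eff}$ is continuous.

**(F2)** For all $0<s<d$ and $\alpha\to\infty$, we have $(N\alpha)^{-1}\log Z_N\to-\mathcal E_V(\mu_V)$. The empirical measure leaves a given weak neighbourhood of $\mu_V$ with probability at most $e^{-cN\alpha}$ for large $N$.

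This bound persists if the gas is reweighted by a factor between $e^{-CN}$ and $e^{CN}$. If the one-point densities $\rho$ of the reweighted gases are uniformly bounded, truncating $g$ shows that $\|g*(\rho-\mu_V)\|_\infty\to0$.

**(F3)** For $s\ge d-2$, the formula $\hat p_t=e^{-t/\hat g}$ defines the transition density of a Brownian or isotropic stable process, with length scale $t^{1/(d-s)}$. The function $p_1$ is Gaussian or comparable to $(1+|z|)^{s-2d}$, and $\int p_t(z)\min(1,|z|^2)\,dz\le Ct$. Moreover $g=\int_0^\infty p_t\,dt$, so $g_\tau=p_\tau*g$ satisfies
$$0\le g_\tau\le g,\qquad\int(g-g_\tau)=\tau,\qquad\|g_\tau\|_\infty+\|g_\tau\|_{\mathsf H}^2\le C\tau^{-s/(d-s)} .$$

**(F4)** We have $\mathsf H\subset L^{2d/s}$, and $\langle v,g*h\rangle_{\mathsf H}=\int vh$ for $h\in L^1\cap L^2$. For $s\ge d-2$, Lipschitz maps fixing $0$ act on $\mathsf H$ by composition, and $\|uv\|_{\mathsf H}\le\|u\|_\infty\|v\|_{\mathsf H}+\|v\|_\infty\|u\|_{\mathsf H}$.

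### 1.6 Outline of the paper

Section 2 bounds conditional densities. Section 3 proves Theorem 1.6 and the variance estimates, and Section 4 the local laws. The global and mesoscopic CLTs are deduced in Sections 5 and 6. Appendix A contains two deterministic lemmas.

## 2 A priori bounds

From now on, $\mathbb P$ denotes $\mathbb P_N^V$ reweighted by $e^{X_U}$, where $U$ is measurable and $\|U\|_\infty\le1$. We write $\mu=\mu_V$, denote by $\rho$ the density of $x_1$, and assume $\alpha\ge1$. In Sections 2 and 3, $V$ may depend on $N$. Constants depend on the gas only through $d$, $s$ and upper bounds for $\|\mu\|_\infty$ and $\gamma$.

Let $k=e^{-\beta g}$. For a family $\zeta$ of at most $N$ points, define a probability density $\pi_\zeta$ and a number $\theta_\zeta$ by
$$\pi_\zeta(x)\propto\exp\Big(U(x)-\alpha V(x)-\beta\sum_{z\in\zeta}g(x-z)\Big),\qquad\theta_\zeta=\beta\|g*\pi_\zeta\|_\infty .$$

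We first construct the cloud which screens a smeared charge at $x$.

**Lemma 2.1.** *Let $\tau=1/\alpha$. For every $x$ there are a function $G_x\ge0$ and a number $c_x\ge0$ such that $Y_x=\alpha G_x\mu$ is a probability density and*
$$G_x+g*Y_x=g_\tau(\cdot-x)+c_x\le C/\beta.\tag{2.1}$$

*Proof.* Let $(S_t)$ be the process of (F3). Put $I_t=\alpha\int_0^t\mu(S_u)\,du$, $q=p_\tau(\cdot-x)$ and $\mathcal Bv=\alpha g*(v\mu)$. By the Markov property, the functions
$$G(y)=\mathbb E_y\int_0^\infty e^{-I_t}q(S_t)\,dt,\qquad h(y)=\mathbb E_ye^{-I_\infty}$$
satisfy $G+\mathcal BG=g*q$ and $h+\mathcal Bh=1$. Since $\mathcal B$ is symmetric in $L^2(\mu)$,
$$\alpha\mu(G)=\alpha\mu\big(h\,(g*q)\big)=\int q\,(1-h)\in[0,1].$$
Also $1=\mu(h+\mathcal Bh)\le(1+\alpha\|g*\mu\|_\infty)\mu(h)$, so $\alpha\mu(h)\ge1/C$. We can thus choose $c_x\in[0,C]$ so that $G_x=G+c_xh$ satisfies $\alpha\mu(G_x)=1$. Finally, $\beta\le\gamma$ and $\beta\|g_\tau\|_\infty\le C\gamma^{d/(d-s)}$. ∎

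**Lemma 2.2 (Mean value inequality).** *For all $\zeta$ and $x$,*
$$\pi_\zeta(x)\le C\exp\Big(-\alpha V_{\rm eff}(x)-\beta\sum_{z\in\zeta}G_x(z)+Y_x(\log\pi_\zeta)\Big).\tag{2.2}$$
*In particular, $\pi_\zeta\le CN$ and $\theta_\zeta\le C\gamma$.*

*Proof.* By (2.1), $g(x-z)-g*Y_x(z)\ge G_x(z)-c_x$. Integrating (2.1) against $\mu$ and using $Y_x(V_{\rm eff})=0$ gives
$$V(x)-Y_x(V)=V_{\rm eff}(x)-(g-g_\tau)*\mu(x)+c_x-\frac1\alpha\ge V_{\rm eff}(x)+c_x-\frac C\alpha .$$
Insert both bounds in $\log\pi_\zeta(x)-Y_x(\log\pi_\zeta)$. The terms in $c_x$ add up to $(\beta|\zeta|-\alpha)c_x\le0$, which proves (2.2).

By Jensen's inequality, $\exp Y_x(\log\pi_\zeta)\le\|Y_x\|_\infty\le CN$. A probability density bounded by $CN$ has potential at most $CN^{s/d}$. ∎

For $j\ge2$, set
$$\omega_j=\beta G_{x_1}(x_j)\exp\Big(-\beta\sum_{i\ge2}G_{x_1}(x_i)\Big).$$
Since $te^{-t}\le1$, we have $\sum_{j\ge2}\omega_j\le1$ for every configuration.

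**Proposition 2.3.** *Let $2\le p\le N$ and $\zeta=(x_{p+1},\dots,x_N)$. Then*
$$\pi_\zeta(x_1)^{p-1}\le C_p\,e^{-\alpha V_{\rm eff}(x_1)}N^{p-1}\,\mathbb E[\omega_2\cdots\omega_p\mid x_1,\zeta].\tag{2.3}$$
*The joint density of $(x_1,\dots,x_p)$ is at most $C_p$. Moreover, if $\pi$ and $\theta$ correspond to the family $(x_3,\dots,x_N)$, then*
$$\rho\le Ce^{-\alpha V_{\rm eff}},\qquad\mathbb E\,\pi(x)^p\le C_p\,\rho(x),\qquad\mathbb E\,\theta^p\le C_p\beta^p.\tag{2.4}$$

*Proof.* Given $x_1$ and $\zeta$, the density of $(x_2,\dots,x_p)$ is proportional to
$$\Pi=\prod_{1\le i<j\le p}k(x_i-x_j)\prod_{i=2}^p\pi_\zeta(x_i).$$
By Jensen's inequality, the integral of $\Pi$ lies in $[e^{-p^2\theta_\zeta},1]$.

Let $Y=Y_{x_1}$. As $\beta g*Y\le C$, the mean of $\log\Pi$ under $Y^{\otimes(p-1)}$ is at least $(p-1)Y(\log\pi_\zeta)-C_p$. Jensen's inequality then gives
$$e^{(p-1)Y(\log\pi_\zeta)}\le C_p\,\mathbb E[Y(x_2)\cdots Y(x_p)\mid x_1,\zeta].$$
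Since $\beta G_{x_1}\le C$, we have $Y(x_j)\exp(-\beta\sum_{z\in\zeta}G_{x_1}(z))\le C_pN\omega_j$. Now (2.3) follows from (2.2).

The conditional density of $x_1$ given $\zeta$ is comparable to $\pi_\zeta$. Hence, for $F\ge0$,
$$\mathbb E[F(x,\zeta)\pi_\zeta(x)]\asymp\rho(x)\,\mathbb E[F(x_1,\zeta)\mid x_1=x].\tag{2.5}$$
Exchangeability and $\sum\omega_j\le1$ give $N^{p-1}\mathbb E[\omega_2\cdots\omega_p\mid x_1]\le C_p$. Therefore
$$\mathbb E\,\pi_\zeta(x)^p\le C_p\,\rho(x)e^{-\alpha V_{\rm eff}(x)}.$$
For $p=2$ the left side is at least $\rho(x)^2/C$, which proves the bound on $\rho$. The joint density is at most $C_p\,\mathbb E\prod_{i\le p}\pi_\zeta(y_i)$ at $(y_1,\dots,y_p)$, and Hölder's inequality bounds this by $C_p$.

Adding a point to $\zeta$ multiplies $\pi_\zeta$ by at most $e^{\theta_\zeta}$, which gives the bound on $\pi$. In particular $\mathbb E\|\pi\|_p^p\le C_p$. The bound on $\theta$ follows, because $\|g*\pi\|_\infty\le1+C_p\|\pi\|_p$ for $p>d/(d-s)$. ∎

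## 3 Variance estimates

### 3.1 Conditioning on all but two particles

Let $K=1-k$ and $a=\beta^{1/s}$, so that $0\le K\le\beta g$ and $Na^d=\gamma^{d/s}$. By Lemma A.1,
$$\hat K(\xi)=\beta\hat g(\xi)\kappa(a\xi),\qquad\hat K\ge-Ca^d,\tag{3.1}$$
where $\kappa$ is bounded and tends to $1$ at the origin. For $h\in L^1\cap L^2$, set
$$Q(h)=(2\pi)^{-d}\int|\hat K||\hat h|^2\le C\beta\,\mathcal I(h),\qquad Q_+(h)=Q(h)+a^d\|h\|_2^2 .$$

Let $\zeta=(x_3,\dots,x_N)$, and write $\mathbb E_\zeta$ for the conditional expectation. Given $\zeta$, the pair $(x_1,x_2)$ has density $Z^{-1}k(x_1-x_2)\pi(x_1)\pi(x_2)$. Both $Z$ and $k*\pi=1-K*\pi$ lie in $[e^{-\theta},1]$. The marginal and the transition operator are
$$\nu=Z^{-1}\pi\,(k*\pi)=(1+O(\theta))\pi,\qquad Tv=\frac{k*(v\pi)}{k*\pi}.$$
The operator $T$ is a self-adjoint contraction of $L^2(\nu)$. We denote the inner product and norm of this space by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$.

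**Lemma 3.1.** *If $v\in L^2(\nu)$ and $\nu(v)=0$, then*
$$\|Tv\|^2\le C\theta\,Q(v\pi)\le C\theta^2\|v\|^2,\qquad-\langle v,Tv\rangle=\int v\pi\;K*(v\pi)+O\big(\theta\,Q(v\pi)\big).$$

*Proof.* Schur's test gives $Q(u\pi)\le C\beta\mathcal I(u\pi)\le C\theta\,\pi(u^2)$ for every $u$. Combined with $|\int u\pi\,K*(v\pi)|^2\le Q(u\pi)Q(v\pi)$, this yields
$$\int|K*(v\pi)|^2\pi\le C\theta\,Q(v\pi).$$
The condition $\nu(v)=0$ reads $\pi(v)=\int\pi\,K*(v\pi)$, so also $\pi(v)^2\le C\theta\,Q(v\pi)$. Both claims now follow from $k*(v\pi)=\pi(v)-K*(v\pi)$. ∎

We use the heat-bath generator $\mathcal L=\sum_iD_i$. It is bounded, self-adjoint and nonnegative on the symmetric functions in $L^2(\mathbb P)$, and its kernel consists of the constants.

### 3.2 Spectral gap and upper bound

We compute all constants for $\gamma\le1$ and then choose $\gamma_0$ small.

**Proposition 3.2.** *Let $\gamma\le\gamma_0$ and let $F\in L^2(\mathbb P)$ be symmetric. Put $A=D_1F$ and $v(x_1)=\mathbb E[A\mid x_1,\zeta]$. Then*
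$$\mathbb E(\mathcal LF)^2\ge(1-C\gamma^{d/s})\,N\,\mathbb EA^2+N(N-1)\,\mathbb E\big[(1-C\theta)Q_+(v\pi)\big].\tag{3.2}$$

*Proof.* **1. Bochner identity.** With $A'=D_2F$, symmetry gives
$$\mathbb E(\mathcal LF)^2=N\,\mathbb EA^2+N(N-1)\,\mathbb EAA'.\tag{3.3}$$
Let $\varphi(x_1)=\mathbb E[F\mid x_1,\zeta]$. Then $A-A'=\varphi(x_1)-\varphi(x_2)$ and $v=(1-T)\varphi$, so $\nu(v)=0$. By Lemma 3.1, $\|T\|\le1/2$ on functions of mean zero. Hence
$$\mathbb E_\zeta AA'=\mathbb E_\zeta A^2-\tfrac12\mathbb E_\zeta(A-A')^2=\mathbb E_\zeta A^2-\langle v,(1-T)^{-1}v\rangle .$$
We have $(1-T)^{-1}=1+T+T(1-T)^{-1}T$ and $\mathbb E_\zeta A^2=\|v\|^2+\mathbb E_\zeta(A-v(x_1))^2$. Lemma 3.1 and (3.1) therefore give
$$\mathbb E_\zeta AA'\ge\mathbb E_\zeta(A-v(x_1))^2+(1-C\theta)Q_+(v\pi)-Ca^d\|v\pi\|_2^2.\tag{3.4}$$

**2. Absorbing the negative term.** By (2.3) with $p=2$,
$$\mathbb E\|v\pi\|_2^2\le C\,\mathbb E[\pi(x_1)v(x_1)^2]\le CN\,\mathbb E[\omega_2v(x_1)^2]\le CN\,\mathbb E[\omega_2A^2]+CN\,\mathbb E(A-v(x_1))^2 .$$
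The function $A$ is symmetric in $x_2,\dots,x_N$, so $(N-1)\mathbb E[\omega_2A^2]=\mathbb E[\sum_j\omega_jA^2]\le\mathbb EA^2$. The last term of (3.4) thus costs at most
$$C\gamma^{d/s}\big(N\,\mathbb EA^2+N(N-1)\,\mathbb E(A-v(x_1))^2\big)$$
in (3.3). For small $\gamma_0$, the second part is absorbed by the first term of (3.4). ∎

*Proof of Theorem 1.6.* Since $\mathbb E[F\mathcal LF]=N\mathbb EA^2$ and $\theta\le C\gamma$, (3.2) gives $\mathcal L^2\ge(1-C\gamma^{d/s})\mathcal L$. The spectral theorem concludes. The argument applies to every tilt $U$. ∎

We now use the last term of (3.2). Define
$$\|h\|_*^2=\frac1{(2\pi)^d}\int\frac{|\hat h|^2}{|\hat K|+a^d},\qquad [h]^2=\beta^{-1}\|h\|_{\mathsf H}^2+\|h\|_\infty^2 .$$
By (3.1), $\beta\hat g/(|\hat K|+a^d)$ is a bounded function of $a\xi$ which tends to $1$ at the origin. So $\|h\|_*^2\le C\beta^{-1}\|h\|_{\mathsf H}^2$. If $\eta\gg N^{-1/d}$, then $a/\eta\to0$, and for fixed $h\in\mathsf H$,
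$$\|h_\eta\|_*^2=(1+o(1))\,\beta^{-1}\eta^s\|h\|_{\mathsf H}^2.\tag{3.5}$$

**Proposition 3.3 (Upper bound).** *Let $\gamma\le\gamma_0$ and $f=f_1+f_2$, with $f_1,f_2$ bounded and $f_2\in\mathsf H$. Then*
$$\operatorname{Var}X_f\le(1+C\gamma^{d/s})N\rho(f_1^2)+\|f_2\|_*^2+C\sqrt\beta\,[f_2]^2.$$

*Proof.* By the spectral gap we can solve $\mathcal LF=X_f-\mathbb EX_f$. Then $\operatorname{Var}X_f=\mathbb E(\mathcal LF)^2$. We also have
$$\operatorname{Var}X_f=\mathbb E[X_f\mathcal LF]=N\,\mathbb E[f_1(x_1)A]+N\,\mathbb E\langle f_2,v\rangle,$$
and $|\langle f_2,v\rangle|\le Z^{-1}\|f_2\,(k*\pi)\|_*\,Q_+(v\pi)^{1/2}$. The Cauchy–Schwarz inequality and (3.2) yield
$$\operatorname{Var}X_f\le\frac{N\rho(f_1^2)}{1-C\gamma^{d/s}}+\frac N{N-1}\,\mathbb E\,\frac{\|f_2-f_2\,(K*\pi)\|_*^2}{Z^2(1-C\theta)} .$$
Now $\|K*\pi\|_\infty\le\theta$ and $\|K*\pi\|_{\mathsf H}^2\le C\beta^2\mathcal I(\pi)\le C\beta\theta$. By (F4), $\|f_2\,(K*\pi)\|_*\le C\sqrt\theta\,[f_2]$. We conclude using $\mathbb E\sqrt\theta\le C\sqrt\beta$ and $1/N\le\beta$. ∎

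### 3.3 Lower bound at every temperature

**Proposition 3.4 (Lower bound).** *Let $\gamma$ be bounded and $\eta\gg N^{-1/d}$. Let $f=f_N$ and $w=w_N$ be uniformly bounded, with $w$ supported in a ball $B$ of centre $E$ and radius $O(\eta)$. Assume that:*

(a) *either $\eta\to0$ and $\rho(|f|)\to0$, or $\eta=1$ and $\rho(w)\to0$;*

(b) *for each $\xi$, the real and imaginary parts $h$ of $w(x)e^{i\xi\cdot(x-E)/\eta}$ satisfy $\operatorname{Var}X_h=o(N^2\eta^{2d})$.*

*Then, for every real sequence $c=c_N$,*
$$\operatorname{Var}X_f\ge2cN\big(\rho(fw)+o(\eta^d)\big)-c^2N\rho(w^2)-c^2N\alpha\big(\mathcal I(w\rho)+o(\eta^{2d-s})\big).$$

*Proof.* We start from $\operatorname{Var}X_f\ge2c\,\mathbb E[X_f\mathcal LX_w]-c^2\,\mathbb E(\mathcal LX_w)^2$. Write $\bar h=h-\nu(h)$. By (2.4), all moments of $\eta^{-d}\pi(B)$ and of $\mathcal I(\pi)\le\theta/\beta$ are bounded. Also $\theta$ is bounded and tends to $0$ in probability.

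**1. The two terms.** For $F=X_w$ we have $A=w(x_1)-Tw(x_2)$. Since $|Tf-\nu(f)|\le C\theta$ pointwise,
$$\mathbb E_\zeta[f(x_1)A]=\nu(fw)-\langle Tf,Tw\rangle=\nu(fw)-\nu(f)\nu(w)+O(\theta\,\pi(B)).$$
By (a), $\mathbb E[X_f\mathcal LX_w]=N(\rho(fw)+o(\eta^d))$. Next, $\mathbb EA^2\le\rho(w^2)$, and Lemma 3.1 gives
$$\mathbb E_\zeta AA'=-\langle\bar w,T\bar w\rangle+\langle\bar w,T^3\bar w\rangle\le(1+C\theta)\,Q(\bar w\pi).$$
In view of (3.3), it remains to prove that
$$\mathbb E[(1+C\theta)Q(\bar w\pi)]\le\beta\big(\mathcal I(w\rho)+o(\eta^{2d-s})\big).\tag{3.6}$$

**2. Concentration of $\pi$.** Let $h$ be as in (b). By (2.4), $\mathbb E\,\mathcal I(h\pi)\le C\eta^{2d-s}$ and $\mathbb E[\nu(h)^2\mathcal I(\pi)]\le C\eta^{2d}$. Lemma 3.1 then gives $\mathbb E|\langle\bar h,T\bar h\rangle|\le C\beta\eta^{2d-s}=o(\eta^{2d})$. Since $\mathbb E_\zeta[h(x_1)h(x_2)]=\nu(h)^2+\langle\bar h,T\bar h\rangle$,
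$$\operatorname{Var}\nu(h)\le\frac{\operatorname{Var}X_h}{N(N-1)}+o(\eta^{2d})=o(\eta^{2d}).$$
Let $\Delta=w(\pi-\rho)$. As $\mathbb E\nu=\rho$ and $\nu=(1+O(\theta))\pi$, the bounded function $\eta^{-2d}\,\mathbb E|\hat\Delta(\xi/\eta)|^2$ tends to $0$ for each $\xi$.

Frequencies below $R/\eta$ therefore contribute $o(\eta^{2d-s})$ to $\mathbb E\,\mathcal I(\Delta)$. The others contribute at most
$$C(R/\eta)^{s-d}\,\mathbb E\|\Delta\|_2^2\le CR^{s-d}\eta^{2d-s}.$$
Letting $R\to\infty$ gives $\mathbb E\,\mathcal I(\Delta)=o(\eta^{2d-s})$.

**3. Conclusion.** We also have $\mathbb E[\nu(w)^2\mathcal I(\pi)]=o(\eta^{2d-s})$. Indeed, it is $O(\eta^{2d})$, and if $\eta=1$ then $\nu(w)\to0$ in probability. Hence $\mathbb E\,Q(\bar w\pi-w\rho)=o(\beta\eta^{2d-s})$.

The same splitting of frequencies, with (3.1) and $a/\eta\to0$, shows that $Q(w\rho)=\beta(\mathcal I(w\rho)+o(\eta^{2d-s}))$. Since $\mathcal I(w\rho)=O(\eta^{2d-s})$, the triangle inequality for $Q^{1/2}$ gives (3.6). ∎

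## 4 Local laws

Both results of this section use the following form of the maximum principle.

**Lemma 4.1.** *Fix $r>0$ and let $\psi=\psi_N$ be continuous with $\operatorname{osc}\psi=o(\alpha)$. For every $x$ there is $y\in B(x,r)$ such that $\psi(y)\ge\psi(x)$ and $\psi(y)-p_t*\psi(y)\ge-o(\alpha)\,t$, uniformly in $x$ and $t>0$.*

*Proof.* Let $0\le\chi\le1$ be a smooth bump supported in $B(x,r)$ with $\chi(x)=1$. Take for $y$ a maximum point of $\psi+(1+\operatorname{osc}\psi)\chi$, and use $|\chi-p_t*\chi|\le C_rt$. ∎

### 4.1 High and intermediate temperatures

**Proposition 4.2.** *Let $\gamma\le\gamma_0$ and $\|U\|_\infty\to0$. If $E_N$ tends to a bulk point $E$, then $|\log(\rho(E_N)/\mu_V(E))|\le C\gamma+o(1)$.*

*Proof.* **1. Comparison with the mean field.** Integrating Proposition 3.3 along the tilts $U+th$ gives
$$\log\mathbb Ee^{X_h-\mathbb EX_h}\le C[h]^2\qquad\text{if }\|U\|_\infty+\|h\|_\infty\le1.\tag{4.1}$$
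Let $\bar\pi$ be the probability density proportional to $\exp(U-\alpha V-(\alpha-\beta)g*\rho)$, and set
$$\ell(x)=\beta\sum_{j\ge2}\big(g*\rho(x)-g(x-x_j)\big).$$
Then $\mathbb E\ell(x)=0$ and $\rho(x)=\bar\pi(x)\,\mathbb E[e^{\ell(x)}/\bar\pi(e^\ell)]$.

Take $\tau=\gamma/\alpha$ and $h=-\beta g_\tau(x-\cdot)$. By (F3) and $\rho\le C$,
$$\ell(x)\le X_h-\mathbb EX_h+C\gamma,\qquad\|h\|_\infty+[h]^2\le C\gamma .$$
So $\mathbb Ee^{2\ell(x)}\le e^{C\gamma}$ by (4.1), and Jensen's inequality gives $\rho\ge e^{-C\gamma}\bar\pi$. In particular $\bar\pi\le C$.

Applying (4.1) to $h=2\beta g*\bar\pi$ now gives $\mathbb Ee^{-2\bar\pi(\ell)}\le e^{C\beta}$. Hence
$$\rho(x)\le\bar\pi(x)\,\mathbb Ee^{\ell(x)-\bar\pi(\ell)}\le e^{C\gamma}\bar\pi(x).$$

**2. Maximum principle.** Near $E$ we thus have $|\log\rho-\psi|\le\delta:=C\gamma+\|U\|_\infty$, where
$$\psi=g*(\alpha\mu-(\alpha-\beta)\rho)+\text{const}.$$
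By (F2), $\operatorname{osc}\psi=o(\alpha)$. Moreover $\psi-p_t*\psi=\int_0^tp_u*(\alpha\mu-(\alpha-\beta)\rho)\,du$.

Apply Lemma 4.1 at $E_N$ and let $t\to0$. This gives $(\alpha-\beta)e^{\psi(y)-\delta}\le\alpha\mu(y)+o(\alpha)$, hence
$$\rho(E_N)\le e^{2\delta}\sup_{B(E_N,r)}\mu+o(1).$$
The same argument for $-\psi$ gives $\rho(E_N)\ge e^{-2\delta}\inf_{B(E_N,r)}\mu-o(1)$. Let $r\to0$. ∎

### 4.2 Every temperature

Consider the setting of Theorem 1.5, with $t$ fixed and $U=0$. Since $f_\eta=\eta^{s-d}g*\phi_\eta$, (F1) shows that for large $N$ the potential $V_{N,t}$ has the same effective potential as $V$, and equilibrium measure
$$\mu=\mu_V+t\alpha^{-1}\eta^{s-d}\phi_\eta.\tag{4.2}$$
As $\|\mu-\mu_V\|_\infty\to0$, the constants of Section 2 do not depend on $t$ for large $N$. Define
$$\Phi=\log\pi_{(x_1,\dots,x_N)}+\alpha V_{\rm eff}=\alpha g*\mu-\beta\sum_ig(\cdot-x_i)+\text{a random constant}.$$

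**Proposition 4.3.** *There are $r,C>0$, independent of $t$, such that $\mathbb E|\Phi(x)|\le C$ on $B(E,r)$ for large $N$. Moreover, $\sup_x\mathbb E|\Phi(x)|=o(\alpha)$.*

*Proof.* Choose $r$ so that $\mu_V\ge\frac34\mu_V(E)$ on $B(E,3r)$. Let $\tau=1/\alpha$ and $\Phi'=\log\pi+\alpha V_{\rm eff}$, with $\pi$ as in (2.4).

Adding a point $z$ to a family $\zeta$ changes $\log\pi_\zeta$ by $-\beta g(\cdot-z)$ plus a constant in $[0,\theta_\zeta]$. After convolution with $p_\tau$, this change is at most $C$ in absolute value. In particular $\Phi\le\Phi'+C$ and $|p_\tau*(\Phi-\Phi')|\le C$. By (2.4) and (2.5),
$$\sup_x\mathbb E\big[e^{\Phi(x)}+e^{\Phi'(x)}\big]\le C.\tag{4.3}$$

Let $R$ be large. By (F3), there is $\varepsilon\in(0,1)$ such that $\varepsilon p_\tau(x-\cdot)\le p_{2\tau}(y-\cdot)$ whenever $|x-y|\le R\tau^{1/(d-s)}$. For a given $x$, set
$$W=e^{-\varepsilon p_\tau*\Phi(x)},\qquad W'=e^{-\varepsilon p_\tau*\Phi'(x)}\asymp W,\qquad u(x)=\mathbb EW.$$
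Let $\rho_x$ be the one-point density of the gas reweighted by $W$. By (2.5), $u(x)\rho_x(y)\asymp\mathbb E[W'\pi(y)]$.

**1. Two bounds on $\rho_x$.** In this step, $C$ does not depend on $R$. By (2.5), (2.3) and the symmetry of $W$,
$$\mathbb E[W'\pi(y)^2]\le C\rho(y)\,N\,\mathbb E[W\omega_2\mid x_1=y]\le Cu(x)\rho_x(y).$$
The Cauchy–Schwarz inequality then gives $\rho_x\le C$.

Next, $\Phi'\le p_{2\tau}*\Phi'+C$ by (F3). If $|x-y|\le R\tau^{1/(d-s)}$, it follows that
$$W'\pi(y)\le C\exp\int\Phi'\,\big(p_{2\tau}(y-\cdot)-\varepsilon p_\tau(x-\cdot)\big).$$
The kernel is nonnegative with mass less than one. Jensen's inequality and (4.3) give $\rho_x(y)\le C/u(x)$ for such $y$. Fixing $R$ large enough, we obtain
$$p_\tau*\rho_x(x)\le C/u(x)+\tfrac14\mu_V(E).\tag{4.4}$$

**2. Maximum principle.** Let $\psi_x=g_\tau*(\mu-\rho_x)$. Jensen's inequality under the reweighted gas gives, for all $z$,
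$$\log u(z)-\log u(x)\ge-\varepsilon\alpha\,(\psi_x(z)-\psi_x(x)).\tag{4.5}$$
As a function of the configuration, $\log W$ has oscillation $O(N)$. So (F2) gives $\sup_x\|\psi_x\|_\infty\to0$, and $\operatorname{osc}\log u=o(\alpha)$.

Apply Lemma 4.1 to $\log u$ at $x\in B(E,r)$. At the resulting point $y$, use (4.5) and let the time in that lemma tend to $0$. We get
$$p_\tau*\rho_y(y)\ge p_\tau*\mu(y)-o(1)\ge\tfrac12\mu_V(E).$$
By (4.4), $u(x)\le u(y)\le C$.

**3. Conclusion.** By Jensen's inequality, $p_\tau*\mathbb E\Phi\ge-C$ on $B(E,r)$. The function $\mathbb E\Phi=\alpha g*(\mu-\rho)+\text{const}$ differs from $p_\tau*\mathbb E\Phi$ by at most $C$, and it has oscillation $o(\alpha)$. Both claims follow, since $\mathbb E\Phi_+\le C$ by (4.3). ∎

## 5 Proof of the global CLT

### 5.1 From variances to Laplace transforms

If $X$ is bounded and $\operatorname{Var}_u$ denotes the variance after reweighting by $e^{uX}$, then
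$$\log\mathbb Ee^{z(X-\mathbb EX)}=\int_0^z(z-u)\operatorname{Var}_u(X)\,du.\tag{5.1}$$

**Lemma 5.1.** *Let $\mathbb P_{N,t}\propto e^{tb_NX_N}\mathbb P_{N,0}$, where each $X_N$ is bounded and $|b_N|\to\infty$. Let $v_N(t)$ be the variance of $X_N$ under $\mathbb P_{N,t}$. Let $v\ge0$ be bounded and measurable on $J=[t_1,t_2]$, and assume*
$$\liminf_Nv_N\ge v\ \text{ a.e. on }J,\qquad\limsup_N\frac{\mathbb E_{N,t_2}X_N-\mathbb E_{N,t_1}X_N}{b_N}\le\int_Jv+D .$$
*Then $\limsup\int_J|v_N-v|\le D$. For every compact $J'\subset(t_1,t_2)$, we have $\limsup\int_{J'}\mathbf d(X_N,v(t))\,dt\le D$, where $\mathbf d$ is computed under $\mathbb P_{N,t}$.*

*Proof.* The difference quotient in the assumption equals $\int_Jv_N$. By dominated convergence, $\int_J(v-v_N)_+\to0$. This gives the first claim. By (5.1),
$$\mathbf d(X_N,v(t))\le\int_{-1}^1(1-|u|)\,|v_N(t+u/b_N)-v(t)|\,du .$$
Integrate over $J'$ and use the continuity of translations in $L^1$. ∎

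For parts (i) and (ii) of Theorem 1.2, take $X_N=\sqrt\beta X_f$ and $b_N=-\sqrt{N\alpha}$, and enlarge $J$ slightly. Then $\mathbb P_{N,t}=\mathbb P_N^{V_t}$ with $V_t=V+tf$. Write $\mu_t=\mu_{V_t}$ and $m(t)=\mu_t(f)$. By (F2),
$$\frac{\mathbb E_{N,t_2}X_N-\mathbb E_{N,t_1}X_N}{b_N}\longrightarrow m(t_1)-m(t_2).\tag{5.2}$$
So we need to prove that $\liminf v_N\ge-m'$ almost everywhere.

### 5.2 The case $s\ge d-2$

**Lemma 5.2.** *For every $V$, every $f\in C_c^2$ and all tilts $\|U\|_\infty\le1$, we have $\liminf\beta\operatorname{Var}X_f\ge\sigma_V^2(f)$.*

*Proof.* Let $w\in C_c(\mathbb R^d)$ with $\mu_V(w)=0$. By (F2), Proposition 3.4 applies with $\eta=1$. Take $c=1/\alpha$. Since $\rho\to\mu_V$ weakly-$*$ in $L^\infty$, we get
$$\liminf\beta\operatorname{Var}X_f\ge2\mu_V(fw)-\mathcal I(w\mu_V)=2\langle f,h\rangle_{\mathsf H}-\|h\|_{\mathsf H}^2,\qquad h=g*(w\mu_V).$$
These functions $h$ form a linear space with orthogonal complement $\mathsf H_V$. The supremum over $w$ is therefore $\sigma_V^2(f)$. ∎

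**Lemma 5.3.** *The function $m$ is Lipschitz, and $0\le-m'(t)\le\sigma^2_{V_t}(f)$ for almost every $t$.*

*Proof.* Let $h_t=g*\mu_t$. By (F1), $\int(h_t+V_t)\,d(\mu_u-\mu_t)\ge0$. Adding the same inequality with $t$ and $u$ exchanged gives
$$\|h_t-h_u\|_{\mathsf H}^2\le(u-t)(m(t)-m(u))=(u-t)\langle f,h_t-h_u\rangle_{\mathsf H}.$$
So $t\mapsto h_t$ is Lipschitz in the Hilbert space $\mathsf H$, hence differentiable almost everywhere. At a point of differentiability,
$$\|\dot h_t\|_{\mathsf H}^2\le-m'(t)=-\langle f,\dot h_t\rangle_{\mathsf H}.$$

Let $v\in\mathsf H$ equal a constant $c$ $\mu_t$-almost everywhere. By (F4), each of $(v-c)_\pm$ is a constant plus an element of $\mathsf H$. The functions $u\mapsto\mu_u((v-c)_\pm)$ are thus differentiable at $t$. They are minimal there, so their derivatives vanish. Hence $\langle v,\dot h_t\rangle_{\mathsf H}=0$, and
$$-m'(t)=-\langle f-v,\dot h_t\rangle_{\mathsf H}\le\|f-v\|_{\mathsf H}\sqrt{-m'(t)} .$$
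Take the infimum over $v$. ∎

*Proof of Theorem 1.2(i).* The two lemmas give $\liminf v_N(t)\ge\sigma_{V_t}^2(f)\ge-m'(t)$ almost everywhere. By (5.2), Lemma 5.1 applies with $v=-m'$ and $D=0$. Along a subsequence, $v_N\to-m'$ almost everywhere. This forces $-m'(t)=\sigma_{V_t}^2(f)$ for almost every $t$. ∎

*Proof of Corollary 1.3.* Almost surely $W$ is $C^2$ and $W(x)=O(\sqrt{\log|x|})$ at infinity. Its Cameron–Martin space is $H^{d+3}(\mathbb R^d)$, which contains $f$. For $f\neq0$ we can therefore write $\varepsilon W=W'+tf$, where $t$ is a nondegenerate Gaussian variable independent of $W'$. Condition on $W'$ and apply part (i) to $V+W'$. ∎

*Proof of Theorem 1.2(iii).* Let $v\in C_c^\infty$ equal a constant $c$ near $\{V_{\rm eff}=0\}$. Apply Proposition 3.3 to $f-c$, with $f_1=v-c$ and $f_2=f-v$. By (2.4), $\alpha\rho(f_1^2)\to0$. With (3.5), this gives $\limsup\beta\operatorname{Var}X_f\le\|f-v\|_{\mathsf H}^2$.

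By off-criticality and Lemma 5.2, $\beta\operatorname{Var}X_f\to\sigma_V^2(f)$ along any sequence of tilts. We conclude by (5.1). ∎

### 5.3 All exponents and all temperatures

*Proof of Theorem 1.2(ii).* By (F1), $\mu_t=\mu_V-t\phi$, so $-m'=\mathcal I(\phi)=\|f\|_{\mathsf H}^2$. By (5.2) and Lemma 5.1, it suffices to show that $\liminf\beta\operatorname{Var}X_f\ge\mathcal I(\phi)$ under $\mathbb P_N^{V_t}$, for each fixed $t$.

**1. Integration by parts.** As $\Omega$ is connected and $\int\phi=0$, there is a vector field $\psi\in C_c^\infty(\Omega;\mathbb R^d)$ with $-\operatorname{div}(\psi\mu_t)=\phi$. Set
$$\partial_\psi=\sum_i\psi(x_i)\cdot\nabla_i,\qquad M=\beta\,\partial_\psi H_N-X_{\operatorname{div}\psi}.$$
The Gibbs density vanishes to infinite order at collisions, so $\mathbb E[FM]=\mathbb E\,\partial_\psi F$ for $F=1$, $X_f$ and $M$. Thus $\mathbb EM=0$ and
$$\mathbb E[X_fM]=N(\mathcal I(\phi)+o(1)),\qquad\mathbb EM^2=\beta\,\mathbb E\,\partial_\psi^2H_N+O(N).\tag{5.3}$$

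**2. Uniform integrability.** By Jensen's inequality, $e^{\beta\mathbb EH_N/2}\le Z_N(\beta/2)/Z_N(\beta)$. So (F2) gives $\limsup N^{-2}\mathbb EH_N\le\mathcal E_{V_t}(\mu_t)$. The law of $(x_1,x_2)$ tends to $\mu_t^{\otimes2}$, and both terms of the energy are lower semicontinuous. Hence $\mathbb Eg(x_1-x_2)\to\mathcal I(\mu_t)$, and $g(x_1-x_2)$ is uniformly integrable.

**3. Second variation.** The pair kernel of $\partial_\psi^2H_N$ is continuous off the diagonal and bounded by $Cg$. Let $\mu^u$ be the image of $\mu_t$ under the flow of $\psi$ at time $u$. Step 2 gives
$$N^{-2}\,\mathbb E\,\partial_\psi^2H_N\longrightarrow\frac{d^2}{du^2}\Big|_{u=0}\mathcal E_{V_t}(\mu^u).$$
The difference $\mu^u-\mu_t=u\phi+O(u^2)$ is a smooth function supported in a fixed compact subset of $\Omega$, where the effective potential vanishes almost everywhere. So $\mathcal E_{V_t}(\mu^u)-\mathcal E_{V_t}(\mu_t)=\frac12\mathcal I(\mu^u-\mu_t)$, and the limit equals $\mathcal I(\phi)$.

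Therefore $\mathbb EM^2=N\alpha(\mathcal I(\phi)+o(1))$. The claim follows from (5.3) and $\mathbb E[X_fM]^2\le\operatorname{Var}X_f\cdot\mathbb EM^2$. ∎

## 6 Proof of the mesoscopic CLT

### 6.1 The three regimes

*Proof of Theorem 1.4.* Both normalizing variances, $n_\eta$ and $\beta^{-1}\eta^s=n_\eta/\lambda$, tend to infinity. By (5.1), it suffices to find the asymptotics of $\operatorname{Var}X_{f_\eta}$ under an arbitrary sequence of tilts with $\|U\|_\infty\to0$. By Proposition 4.2, $\rho=\mu_V(E)e^{O(\gamma)+o(1)}$ uniformly within distance $O(\eta)$ of $E$.

Let $h\in\mathsf H$ be bounded with compact support. Proposition 3.3 with $f_2=h_\eta$, together with (3.5), gives
$$n_\eta^{-1}\operatorname{Var}X_{f_\eta}\le e^{C\gamma+o(1)}\|f-h\|_2^2+(1+o(1))\lambda^{-1}\|h\|_{\mathsf H}^2.\tag{6.1}$$

Let $\phi\in C_c^\infty$, and apply Proposition 3.4 with $w=\mu_V(E)\phi_\eta/\rho$. Hypothesis (b) holds, because the spectral gap bounds the variances there by $CN\eta^d$. We get
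$$n_\eta^{-1}\operatorname{Var}X_{f_\eta}\ge2c\Big(\int f\phi+o(1)\Big)-c^2e^{C\gamma+o(1)}\|\phi\|_2^2-c^2\lambda\big(\mathcal I(\phi)+o(1)\big).\tag{6.2}$$

**Rigid regime.** Take $h=f$ and $c=1/\lambda$. The two bounds match, since $\sup_\phi\big(2\int f\phi-\mathcal I(\phi)\big)=\|f\|_{\mathsf H}^2$.

**Poisson regime.** Here $\gamma\to0$. Take $h=0$ and $c=1$, and let $\phi\to f$ in $L^2$.

**Critical regime.** Again $\gamma\to0$, and we take $c=1$. Optimizing frequency by frequency and using the density of $C_c^\infty$,
$$\inf_h\Big(\|f-h\|_2^2+\lambda_*^{-1}\|h\|_{\mathsf H}^2\Big)=\Sigma^2_{\lambda_*}(f)=\sup_\phi\Big(2\int f\phi-\|\phi\|_2^2-\lambda_*\mathcal I(\phi)\Big).$$
So (6.1) and (6.2) match in this case too. ∎

### 6.2 The rigid regime at every temperature

*Proof of Theorem 1.5.* Note that $\lambda\to\infty$ forces $\eta\gg N^{-1/d}$. We apply Lemma 5.1 with $b_N=(\beta\eta^{-s})^{-1/2}$, $X_N=X_{f_\eta}/b_N$ and $v=\mathcal I(\phi)=\|f\|_{\mathsf H}^2$. Fix $t$ and let $\mu$ be given by (4.2). For $q\in L^1\cap L^\infty$ with $\int q=0$,
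$$\beta\big(X_{g*q}-N\mu(g*q)\big)=-\int\Phi\,q.\tag{6.3}$$

**1. The mean.** Take $q=\eta^{s-d}\phi_\eta$. Proposition 4.3 and (4.2) give
$$b_N^{-1}\,\mathbb E_{N,t}X_N=\alpha\eta^{-s}\mu_V(f_\eta)+t\,\mathcal I(\phi)+O(1)$$
for large $N$, with an implied constant independent of $t$. So the second hypothesis of Lemma 5.1 holds with $D$ independent of $J$.

**2. Law of large numbers.** Every $h\in C_c^\infty$ can be written as $h=g*q_0$, where $q_0$ is a multiple of $(-\Delta)^{(d-s)/2}h$. We have $\int q_0=0$ and $|q_0(x)|\le C(1+|x|)^{s-2d}$.

The function $q=\eta^{s-d}(q_0)_\eta$ has $L^1$ norm $O(\eta^s)$, of which $O(\eta^d)$ lies outside $B(E,r)$. By (6.3) and Proposition 4.3,
$$\mathbb E|X_{h_\eta}-N\mu(h_\eta)|\le C\beta^{-1}\eta^s+o(N\eta^d)=o(N\eta^d).$$
By the bound on joint densities in Proposition 2.3, $X_{h_\eta}/(N\eta^d)$ has bounded third absolute moment. Hence $\operatorname{Var}X_{h_\eta}=o(N^2\eta^{2d})$, and $\rho(E+\eta\,\cdot)\to\mu_V(E)$ weakly-$*$ in $L^\infty$.

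**3. Conclusion.** By Step 2, Proposition 3.4 applies to $f_\eta$ and $w=\phi_\eta$. With $c=1/\lambda$ it gives
$$\liminf v_N(t)\ge2\int f\phi-\mathcal I(\phi)=\mathcal I(\phi).$$
Lemma 5.1, applied on $J=[-L-1,L+1]$, completes the proof. ∎

## Appendix A. Two deterministic lemmas

**Lemma A.1.** *The kernel $K=1-e^{-\beta g}$ satisfies (3.1).*

*Proof.* We have $K(x)=K_1(x/a)$ with $K_1=1-e^{-g}$, and $\beta\hat g(\xi)=a^d\hat g(a\xi)$. Set $\kappa=\hat K_1/\hat g$.

For $s'\in[s,2s]$ and every multi-index $j$, we have $|\partial^j(K_1-g)(x)|\le C_j|x|^{-s'-|j|}$ for $x\neq0$. If also $s'<d$, a dyadic decomposition and integration by parts give $|\hat K_1-\hat g|\le C|\xi|^{s'-d}$.

The choice $s'=s$ shows that $\kappa$ is bounded. A choice $s'>s$ shows that $\kappa\to1$ at the origin. So $\hat K_1$ is positive near the origin and bounded elsewhere. ∎

**Lemma A.2.** *If $s\ge d-2$, then $\mu_V$ has a bounded density.*

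*Proof.* Let $h=g*\mu_V$ and $x\in\operatorname{supp}\mu_V$. By (F1), $h(x)\le c_V-V(x)$, while $h\ge\max(c_V-V,0)$ almost everywhere. Since $V$ is $C^2$,
$$2h(x)-h(x+z)-h(x-z)\le C\min(1,|z|^2)\quad\text{for almost every }z.$$
Integrating against $p_t$ gives $\int_0^tp_u*\mu_V(x)\,du\le Ct$. With $t=r^{d-s}$, this yields $\mu_V(B(x,r))\le Cr^d$ for all $r>0$. ∎
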